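# A Runge theorem for special Lagrangians, and compact special Lagrangians with arbitrary conical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite list of regular special Lagrangian cones in $\mathbb C^3$ is the list of singularities of a compact embedded special Lagrangian in a compact Ricci-flat threefold with holonomy $SU(3)$. In all dimensions $m\ge3$ we construct complete examples in $\mathbb C^m$ with prescribed cones at prescribed points, determine which lists of cones occur on compact immersed special Lagrangians in the standard flat tori, and prove a Runge approximation theorem. The main step shows that any graded Lagrangian, however large its phase, becomes special after finitely many planar ends are grafted onto it.

## 1. Introduction

Throughout, $m\ge 3$ and SL means special Lagrangian of phase zero. A *cone* is an SL cone $\mathcal C\subset\mathbb C^m$ whose link is a smooth compact embedded submanifold of the sphere. Conical singularities are meant in Joyce's sense [J, §3.3].

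### Previous results

Joyce [J] developed the regularity, deformation and desingularization theory of compact SL submanifolds with conical singularities. Many cones are known, including cones in $\mathbb C^3$ with links of arbitrarily large genus [HK]. Much less is known about which cones occur on global objects.

* Imagi [I] constructed compact examples with one singular point, modelled on the stable Harvey–Lawson $T^2$-cone, in *almost* Calabi–Yau threefolds. We know of no earlier example in a compact Ricci-flat threefold whose cone is not a union of planes.
* Pacini [P] constructed complete examples in $\mathbb C^m$ with several singular points, for cones that are stable in Joyce's sense.
* Dimler and Gaia [DG] realized any finite list of cones, suitably arranged, on a connected SL *with boundary*. They asked for complete or global examples.

### Results

Let $\zeta=e^{2\pi i/3}$ and $\mathbb T^{2m}=\mathbb C^m/\Gamma$, where $\Gamma$ is $\mathbb Z[i]^m$ or $\mathbb Z[\zeta]^m$. Let
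$$\pi:Z\to(\mathbb C^3/\mathbb Z[\zeta]^3)/\langle\zeta\rangle$$
be the blow-up of the 27 singular points, with exceptional divisors $D_i$. Then $Z$ is a simply connected Calabi–Yau threefold [B]. For small $s>0$ let $\omega_s$ be the Ricci-flat Kähler form in the class $\pi^*[\omega]-s\sum[D_i]$. It has holonomy $SU(3)$. Let $\Omega_s$ be the normalized positive multiple of $\pi^*\Omega$.

**Theorem A.** *Let $\mathcal C_1,\dots,\mathcal C_N$ be any cones in $\mathbb C^3$. For all sufficiently small $s$, $(Z,\omega_s,\Omega_s)$ contains a compact embedded SL which is smooth and connected away from $N$ points, and has conical singularities with cones $\mathcal C_1,\dots,\mathcal C_N$ at these points. The same holds in $\mathbb T^6$.*

*If $N=0$ and $Y$ is any closed connected oriented 3-manifold, the SL can be chosen diffeomorphic to $Y\#aT^3\#b(S^1\times S^2)$ for some $a,b$.*

**Theorem B.** *Given cones $\mathcal C_1,\dots,\mathcal C_N$ and distinct points $p_1,\dots,p_N$ in $\mathbb C^m$, there is a connected, asymptotically conical, immersed SL without boundary whose singular points are the $p_i$, with cones $\mathcal C_i$. Its self-intersections are finitely many transverse double points. If $m=3$ it can be chosen embedded.*

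**Theorem C (Runge theorem).** *Let $f:L'\to\mathbb C^m$ be any SL immersion and let $K\subset L'$ be compact. Then $f|_K$ can be approximated in $C^\infty$ by restrictions to $K$ of complete connected SL immersions with finitely many ends, all planar. For any given accuracy and all large $R$, it can also be approximated by restrictions of SL immersions of closed connected manifolds into $\mathbb C^m/R\Gamma$.*

Call a list of cones *formally bounding* if there is a compact oriented manifold $W$ bounding the union of the links with the following property. Attach the truncated punctured cones to $W$ to form an oriented manifold $L$. Then the trivialization $TL\otimes\mathbb C\cong\mathbb C^m$ given on the cones extends over $L$, with $\Omega$ positive on oriented real frames.

**Theorem D.** *A list of cones in $\mathbb C^m$ is the list of conical singularities of a compact immersed SL in $\mathbb T^{2m}$ if and only if it is formally bounding. The SL can be chosen connected, with only transverse double points. For every cone $\mathcal C$, the list $\mathcal C,e^{i\pi/m}\mathcal C$ is formally bounding.*

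Thus every cone occurs on a compact SL. The topological condition is not vacuous: some links are not null-cobordant [HP].

The construction does not control volume or homology class. In Theorem A the threshold for $s$ depends on the data. For $m\ge4$ we do not remove the double points.

### Method

We graft a fixed SL model onto a Lagrangian at the points of a very fine net. The new ends screen the Laplacian, so that its inverse is bounded independently of the original Lagrangian. We can therefore lower the supremum of the phase by a *definite* amount, and after finitely many steps the phase vanishes (§5). The new ends also absorb the obstructions coming from unstable cones. We then make the self-intersections transverse (§6) and close up the ends with flat tori (§7).

Removing obstructions by grafting many bubbles is an idea of Taubes [Ta]. Donaldson [D] and Gournay [G] used it to prove Runge theorems for instantons and pseudoholomorphic maps. Screening is familiar from perforated domains [CM]. For minimal surfaces in $\mathbb R^3$, an analogue of Theorem C is due to López [Lo]. Section 3 is a variant of the gluing theorems in [J, Le, P], and we prove the version we need.

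## 2. Preliminaries

### Conifolds

Let $X$ be a flat Calabi–Yau manifold, that is, one locally isomorphic to $(\mathbb C^m,\omega,\Omega)$. An oriented Lagrangian immersion $f:L\to X$ is *graded* if it comes with a function $\theta:L\to\mathbb R$, its *phase*, such that $f^*\Omega=e^{i\theta}\mathrm{vol}$. It is *special* if $\theta=0$. Asymptotic estimates $O(r^\gamma)$ for smooth objects include the bounds $O(r^{\gamma-j})$ on all $j$-th derivatives.

Fix $\mu\in(2,3)$ such that $\mu(\mu+m-2)$ is not an eigenvalue of the link of any prescribed cone. A *conifold* is a graded Lagrangian immersion with compactly supported phase, such that $L$ is the union of a compact set and finitely many pieces of the following two kinds.

* A *tip* is a piece $\Sigma\times(0,r_0)$, where $\Sigma$ is the link of a cone, on which $f(y,r)=p+ry+O(r^{\mu-1})$ in a flat chart. The *vertices* $p$ of different tips are distinct.
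* An *end*, allowed only if $X=\mathbb C^m$, is a piece $\Sigma\times(R,\infty)$, where $\Sigma$ is the connected link of a cone, on which $f(y,r)=q+ry+O(r^{-3/2})$. It is *planar* if the cone is a plane.

A conifold is *generic* if the links of its ends are disjoint, no point of $L$ maps to a vertex, and all multiple points are transverse double points. There are then finitely many double points. It is *embedded* if it is generic and has none.

### Norms and deformations

A *scale function* is a function $\rho>0$ such that each ball $B(x,2\rho(x))\subset L$, rescaled by $1/\rho(x)$, is a graph with uniformly bounded $C^6$ norm, and $\rho$ varies by a bounded factor on it. On tips and ends we take $\rho$ comparable to $r$.

For a function $h$ and a 1-form $\xi$, let $|h|_x$ be the $C^{0,1/2}$ norm of $h$ and $|\xi|_x$ the $C^{1,1/2}$ norm of $\rho(x)^{-2}\xi$, both on the rescaled ball $B(x,\rho(x))$. Thus $|\xi|_x$ controls $\rho^{-1}|\xi|+|\nabla\xi|$. For a weight $w>0$ put $\|\cdot\|_w=\sup_x|\cdot|_x/w(x)$.

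The *standard weight* $w$ is $r^{\mu-2}$ on tips and $r^{-5/2}$ on ends. Let $\mathcal X$ be the space of closed 1-forms, and $\mathcal Y$ the space of functions, with finite norm for this weight.

Let $\tau(U,V,W)=\langle \mathrm{II}(U,V),JW\rangle$, and let $\tau_V$ be the endomorphism associated with $\tau(V,\cdot,\cdot)$. Both $\tau$ and $\nabla\tau$ are totally symmetric. For a small 1-form $\xi$, define a small tangent field $V$ pointwise, and then a map $f_\xi$, by
$$V^\flat-\tfrac12\tau(V,V,\cdot)=\xi,\qquad f_\xi=f+JV. \tag{2.1}$$
Then $df_\xi=(I-\tau_V)+J\nabla V$, and differentiating (2.1) gives $f_\xi^*\omega=-d\xi$. So for closed $\xi$ the immersion $f_\xi$ is Lagrangian, with phase
$$\Theta(\xi)=\theta+\operatorname{Im}\log\det(I-\tau_V+i\nabla V)=\theta+\operatorname{div}\xi+Q(\xi).$$
Here $Q(0)=0$ and
$$|DQ(\xi)\eta|_x\le C|\xi|_x|\eta|_x\quad\text{when }|\xi|_x\le c. \tag{2.2}$$
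The constants depend only on the rescaled geometry at $x$.

We use three further facts.

1. The variation field $Y$ of $f_{\xi+s\eta}$ satisfies $\omega(df_\xi\,\cdot,Y)=\eta$. Hence, if $\Theta(\xi)=0$, then $D\Theta(\xi)$ is the divergence operator of $f_\xi$.
2. Suppose $\xi\in\mathcal X$, $\sup_x|\xi|_x$ is small, and $\Theta(\xi)$ is smooth with compact support. Schauder estimates on rescaled balls then show that $f_\xi$ is a conifold with the same vertices, cones and asymptotic cones.
3. Genericity and the number of double points are preserved when $\sup_x|\xi|_x$ is small enough.

**Lemma 2.1.** *Let $F$ be a $C^1$ map between Banach spaces, defined for $\|\xi\|\le c_0$, with $\|DF(\xi)-DF(0)\|\le C_0\|\xi\|$. Suppose $DF(0)$ has a right inverse $P$ with $\|P\|\le\Lambda$, where $\Lambda\ge1$. If $\|F(0)\|\le c(c_0,C_0)\Lambda^{-2}$, then $F$ has a zero $\xi$ with $\|\xi\|\le2\Lambda\|F(0)\|$, and $DF(\xi)$ has a right inverse of norm at most $2\Lambda$.*

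*Proof.* The map $h\mapsto h-F(Ph)$ is a contraction of the ball of radius $2\|F(0)\|$. At its fixed point, $\xi=Ph$ is a zero of $F$ and $\|DF(\xi)P-I\|\le\frac12$. ∎

### Linear theory

Let $\mathcal U$ be the $C^{2,1/2}$ space with weight $\rho^2w$, that is, with rate $\mu$ on tips and $-\frac12$ on ends. Neither rate is an indicial root. We use two standard results [LM, M].

**(L1)** The operator $\Delta:\mathcal U\to\mathcal Y$ is Fredholm. Its image is the $L^2$-annihilator of a finite-dimensional space of smooth harmonic functions. It is an isomorphism if there are no tips and every component has an end.

**(L2)** Let $u$ be defined near infinity in $\mathbb R^m$, with $u\to0$ and $\Delta u=O(r^{-\gamma-2})$, where $0<\gamma\notin\mathbb Z$. Then $u=\sum_l r^{2-m-2l}H_l+O(r^{-\gamma})$. The sum is finite and $H_l$ is a homogeneous harmonic polynomial of degree $l$.

A planar end is the graph of $\nabla\varphi$ over an affine plane, with $\varphi=O(r^{-1/2})$ and $\Delta\varphi=O(|\nabla^2\varphi|^3)$. By (L2), $\varphi=O(r^{-1})$. Iterating (L2) also shows that a harmonic function $c+O(r^{-1/2})$ on such an end has the form
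$$c+ar^{2-m}+O(r^{1-m}). \tag{2.3}$$

**Lemma 2.2.** *Let $U\subset L$ be open and meet every component. There is a bounded linear map $S:\mathcal Y\to\mathcal U$ such that $\Delta Sh-h$ always lies in a fixed finite-dimensional subspace of $C_c^\infty(U)$.*

*Proof.* By unique continuation, no nonzero harmonic function vanishes on $U$. So finitely many elements of $C_c^\infty(U)$ span a complement of the image in (L1). ∎

The periods of a form in $\mathcal X$ vanish on tips and ends, by its decay. Hence $d\,\mathcal U$ has finite codimension in $\mathcal X$, and $\operatorname{div}:\mathcal X\to\mathcal Y$ is Fredholm. A special conifold is *unobstructed* if the image consists of all $h\in\mathcal Y$ with integral zero on each component without ends. Special conifolds without tips are unobstructed.

**Lemma 2.3.** *Let $M\to\mathbb C^m$ be an unobstructed special conifold in which every component has an end. Then the asymptotic cones of its ends can be moved by independent small elements of $SU(m)\ltimes\mathbb C^m$, through a small deformation of $M$ that keeps it special and unobstructed and fixes its vertices and their cones.*

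*Proof.* Apply to each end the flow of the Hamiltonian generating its motion, cut off to vanish on a large ball. The induced geometry and the phase change only on a compact set, and only slightly. Apply Lemma 2.1. ∎

### Lawlor necks

Fix a form $\alpha$ on $\mathbb C^m$ with $d\alpha=\operatorname{Im}\Omega$. The *charge* of an end of a special conifold is the integral of $\alpha$ over a cross-section, oriented as the boundary of the inner part. The charges sum to zero by Stokes' theorem.

An ordered pair of SL planes is a *Lawlor pair* if it is $SU(m)$-equivalent to $(\mathbb R^m,\operatorname{diag}(e^{i\phi_j})\mathbb R^m)$ with $\phi_j>0$ and $\sum\phi_j=\pi$. We use the following facts [La], [J, §§6, 9.1].

* Being a Lawlor pair is an open condition. For $m=3$, every transverse pair of SL planes is a Lawlor pair in one of its two orders.
* Each Lawlor pair is the pair of asymptotic planes of an embedded special conifold $S^{m-1}\times\mathbb R$, the *Lawlor neck*.
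* The two charges of the neck are nonzero. The first has the same sign for all pairs, and scaling the neck makes its size arbitrary.

Any two SL planes are joined by arbitrarily long chains in which consecutive planes form Lawlor pairs. Indeed, the set of $g\in SU(m)$ for which $(\mathbb R^m,g\mathbb R^m)$ is a Lawlor pair is open and nonempty. The products of at least $n$ such elements form an open subsemigroup of a compact connected group, and hence the whole group.

## 3. Gluing

Let $A\to X$ be an unobstructed special conifold. Let $B=\bigsqcup B_e$ be a finite union of connected unobstructed special conifolds in $\mathbb C^m$, each having ends, all of them planar. Write $\Pi_E$ for the affine plane of an end $E$, and fix $c_E\in\Pi_E$.

Suppose we are given points $q_e\in X$, and distinct points $x_E\in A$, one for each end $E$ of each $B_e$. We require that, in a flat chart centred at $q_e$, the point $x_E$ maps to $tc_E$ and $A$ is tangent there to $t\Pi_E$. For Lawlor necks we take $c_E=0$, so the condition does not involve $t$. In §7 it is achieved by translating components of $A$, and moving $q_e$ and $x_E$, by $O(t)$. This affects none of the estimates below.

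Assume one of the following.

* **(O)** $X=\mathbb C^m$ and every component of $A$ has an end.
* **(C)** $A$ has no ends. For each of its components $A_0,\dots,A_n$, the charges of the ends $E$ with $x_E\in A_j$ sum to zero. The graph with vertices $A_j$, whose edges are those $B_e$ that are Lawlor necks, is connected.

**Proposition 3.1.** *For small $t>0$ there is an unobstructed special conifold $M_t$, obtained by attaching each end $E$ of $tB$ to $A$ at $x_E$. Its vertices and cones are those of $A$ and of the $q_e+tB_e$, and its asymptotic cones are those of $A$. Moreover:*

**(a)** *Outside shrinking neighbourhoods of the $x_E$, $M_t$ is a deformation of $A$ with $\sup|\xi|_x\to0$. On compact subsets of $A\setminus\{x_E\}$, $\xi=o(t)$ and $\xi\to0$ smoothly. In the chart at $q_e$, the inner part of $t^{-1}M_t$ converges smoothly to $B_e$ on compact sets. If $B_e$ is generic and no other part of $A$ approaches $q_e$, then $M_t$ is generic in a fixed neighbourhood of $q_e$, with as many double points there as $B_e$.*

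**(b)** *In case (O), let $\eta\in\mathcal X(A)$ satisfy $\operatorname{div}\eta=h\in C_c^\infty(A\setminus\{x_E\})$. Then there are $\eta_t\in\mathcal X(M_t)$ with $\operatorname{div}\eta_t=h$ and $\eta_t\to\eta$ uniformly on compact subsets of $A\setminus\{x_E\}$.*

**(c)** *In case (O), suppose the data are invariant under a finite group of isometries preserving each of $\omega$ and $\operatorname{Im}\Omega$ up to sign. Then $M_t$ can be chosen invariant.*

*Proof.* **Approximate solution.** Let $r$ be the distance from $tc_E$ in $t\Pi_E$. Over this plane, $A$ has a potential of size $O(r^3)$, and $tB$ has the potential $t^2\varphi(\cdot/t)=O(t^3/r)$. Interpolate between them on $r_t\le r\le2r_t$, where $r_t=t^{4/5}$. This gives a conifold $N_t$, with a scale function whose bounds are uniform in $t$.

Use the weight $b$ equal to $w_B$ on the inner parts, $(t/r)^{5/2}$ on the connecting annuli, and $t^{5/2}w_A$ on the rest of $A$. It is uniformly bounded above, so (2.2) gives a uniform quadratic estimate in $\|\cdot\|_b$. Also
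$$\|\Theta(0)\|_b\le C\big((t/r_t)^3+r_t\big)(r_t/t)^{5/2}\le Ct^{1/10}.$$

**Right inverse.** In case (C), choose nonzero bump functions $\psi_j\ge0$ on $A_j\setminus\{x_E\}$, and put
$$\mathcal D(\xi,\lambda)=\operatorname{div}\xi-t^{5/2}\sum_{j=0}^n\lambda_j\psi_j .$$
In case (O), omit $\lambda$. Let $\|h\|_b\le1$, and split $h=h_B+h_A$ with a cutoff on $[r_t,2r_t]$.

Since $B$ is unobstructed, we can solve $\operatorname{div}\xi_B=h_B$ on $tB$ with bounded norm.

On a fixed punctured ball about $x_E$ in $A$ we have $\Delta r^{-1/2}\le-cr^{-5/2}$. So the Dirichlet problem $\Delta u=h_A$ there has a solution with $|u|\le Ct^{5/2}r^{-1/2}$. Cut it off, and solve for the remainder using the unobstructedness of $A$. This gives $(\xi_A,\lambda)$ of bounded norm with $\mathcal D(\xi_A,\lambda)=h_A$ on $A\setminus\{x_E\}$.

On the annuli, $\xi_A$ and $\xi_B$ have primitives of size $Cr^2b$. Cut off the primitive of $\xi_B$ between $2r_t$ and $t^{1/2}$, and that of $\xi_A$ between $t^{9/10}$ and $r_t$. Use logarithmic cutoffs, whose scale-invariant derivatives are $O(1/|\log t|)$. On $t^{9/10}\le r\le t^{1/2}$, the metrics of $A$, $tB$ and $N_t$ differ by $o(1)$ in scale-invariant norms. The sum of the two cut-off forms therefore solves $\mathcal D(\xi,\lambda)=h$ on $N_t$ up to an error of norm $o(1)$. All choices are linear in $h$, so $\mathcal D$ has a uniformly bounded right inverse.

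**Case (O).** Lemma 2.1 gives $\xi$ with $\Theta(\xi)=0$ and $\|\xi\|_b\to0$. It also gives a uniformly bounded right inverse for the divergence of the resulting $M_t$.

For (b), cut off as above the local primitives of $\eta$ that vanish at the $x_E$, obtaining $\eta'$. Then $\|t^{5/2}\eta'\|_b$ is bounded and $\|t^{5/2}(\operatorname{div}_{M_t}\eta'-h)\|_b\to0$. Correct $\eta'$ using the right inverse. The correction tends to zero on compact subsets of $A\setminus\{x_E\}$, where $b$ is comparable to $t^{5/2}$.

For (c), construct $N_t$ equivariantly. The map $\Theta$ is equivariant if antisymplectic elements act on forms and functions with an extra minus sign. Average the right inverse over the group.

**Case (C).** Fix a cross-section $S_E$ of each end of $B$. Let $\Phi_E(\xi)$ be the integral of $\alpha$ over the deformed $S_E$, computed in the rescaled chart. It is a smooth function of the rescaled $\xi$ near $S_E$, independent of $t$. Its value at $0$ is the charge of $E$. At a special immersion its derivative in the direction $\eta$ is the flux of $\eta$ through $S_E$, because $\iota_{JV}\operatorname{Im}\Omega=\iota_V\operatorname{Re}\Omega$. Put $G_j=\sum_{x_E\in A_j}\Phi_E$, so that $G_j(0)=0$. We solve
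$$\Theta(\xi)=t^{5/2}\sum_{j=0}^n\lambda_j\psi_j,\qquad G_1(\xi)=\dots=G_n(\xi)=0. \tag{3.1}$$

On a Lawlor neck $B_e$, let $h_e$ be the harmonic function with limits $0$ and $1$. Its fluxes through the two ends are $\pm\int|dh_e|^2\ne0$. Rescale and cut off $dh_e$ as above, and correct it by the right inverse of $\mathcal D$. This gives a bounded element of $\ker\mathcal D$. Its fluxes tend to those of $dh_e$ at the ends of $B_e$, and to zero at all other ends of $B$.

Since the graph is connected, these elements allow us to prescribe $DG_1,\dots,DG_n$ with uniform bounds. So Lemma 2.1 solves (3.1), with $\|\xi\|_b+|\lambda|\to0$.

Let $N_j$ be the part of the solution that is bounded by the $S_E$ and corresponds to $A_j$. Capping it with small discs gives a cycle homologous to $A_j$. Hence
$$\int_{N_j}\sin(t^{5/2}\lambda_j\psi_j)\,\mathrm{vol}=\int_{N_j}\operatorname{Im}\Omega=-t^mG_j(\xi).$$
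The phase vanishes on the inner parts, so Stokes' theorem gives $\sum_{j=0}^nG_j(\xi)=0$. Thus all $G_j$ vanish, all $\lambda_j$ vanish, and the solution is special.

To see that it is unobstructed, let $\int h=0$. The linearization of (3.1) at the solution is onto. So we can solve $\mathcal D(\eta,\lambda)=h$ on $M_t$ with the flux of $\eta$ out of $N_j$ equal to $\int_{N_j}h$, for $j\ge1$. The divergence theorem gives $\lambda_j=0$ for $j\ge1$, and then $\lambda_0=0$.

**Part (a).** The convergence follows from $\|\xi\|_b\to0$ and elliptic regularity. If $B_e$ is generic, its planes are pairwise transverse. For $R$ large and $r_0$ small, the sheets in $Rt\le|z|\le r_0$ are graphs over these planes with small slope and small relative height, so they are disjoint. In $|z|\le Rt$, use the stability of genericity. ∎

## 4. A model with one very flat end

**Lemma 4.1.** *For every integer $k\ge2$ there is a special conifold $G\to\mathbb C^m$ without tips, diffeomorphic to $\mathbb R^m$ minus $2k$ points, with planar ends $E_0,\dots,E_{2k}$, such that $E_0$ is the graph of $\nabla\varphi$ over $\mathbb R^m$ with $\varphi=O(r^{-k})$.*

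*Proof.* Let the dihedral group of order $2k$ act on the first two coordinates of $\mathbb R^m$. Extend the action to $\mathbb C^m$ by $z\mapsto Rz$ for rotations and $z\mapsto R\bar z$ for reflections. Choose $x_0\in\mathbb R^m$ with trivial stabilizer, and a plane through $x_0$ forming a Lawlor pair with $\mathbb R^m$. Use Proposition 3.1(c) to attach the $2k$ images of this plane to $\mathbb R^m$ by Lawlor necks.

Invariance gives $\varphi\circ R=(\det R)\varphi$. Suppose $\varphi=O(r^{-\gamma})$, where $\gamma$ is a positive half-integer. Then $\Delta\varphi=O(r^{-3\gamma-6})$, so (L2) gives
$$\varphi=\sum_l r^{2-m-2l}H_l+O(r^{-\gamma-1}).$$
By averaging we may assume $H_l\circ R=(\det R)H_l$. Such a polynomial vanishes on $k$ hyperplanes, so it is zero if $l<k$. Hence $\varphi=O(r^{-\gamma-1}+r^{2-m-k})$. Iterating from $\gamma=\frac12$ proves the claim. ∎

From now on fix
$$k=2m+3,\qquad q=m-\tfrac32,$$
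and fix $G$. On $E_0$ let $r$ be the radius in $\mathbb R^m$. On the other ends let $r=|z|$.

**Lemma 4.2.** *There is a smooth function $\beta>0$ on $G$ with $\Delta\beta<0$ everywhere, equal to $\beta_\infty-r^{-q}$ far out on $E_0$ and to $r^{-1/2}$ far out on the other ends. Here $\beta_\infty>0$ is a constant.*

*Proof.* Let $\beta'$ be smooth, equal to $-r^{-q}$ far out on $E_0$ and to $r^{-1/2}$ far out on the other ends. Since $\frac12<m-2<q$, we have $\Delta\beta'<0$ outside a compact set. Choose $\chi\in C_c^\infty(G)$ with $\Delta\beta'<\chi$ everywhere, and solve $\Delta v=-\chi$ by (L1).

Let $h$ be the harmonic function with limit $1$ on $E_0$ and $0$ on the other ends. Its flux through $E_0$ is $\int|dh|^2\ne0$. So by (2.3), after adding a multiple of $h$ to $v$, we have $v=\beta_\infty+O(r^{1-m})$ on $E_0$ and $v=O(r^{2-m})$ on the other ends.

These remainders decay faster than $r^{-q}$ and $r^{-1/2}$ respectively. Cutting them off far enough out therefore preserves $\Delta(\beta'+v)<0$. Call the result $\beta$. It has no local minimum, increases outwards on $E_0$, and tends to $0$ on the other ends. So it is positive. ∎

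## 5. Lowering the phase

This is the main step. The essential point is that $\delta$ does not depend on $L$.

**Proposition 5.1.** *For every $\theta_*$ there is $\delta=\delta(m,\theta_*)>0$ with the following property. Let $f:L\to\mathbb C^m$ be a conifold with $\sup|\theta|\le\theta_*$, and let $K\subset L\setminus\operatorname{supp}\theta$ be compact. Then there is a conifold $f':L\setminus F\to\mathbb C^m$, with $F$ finite and disjoint from $K$, such that:*

1. *$\sup|\theta'|\le\max(0,\sup|\theta|-\delta)$;*
2. *$f'$ has the vertices, cones and asymptotic cones of $f$, together with a new planar end at each point of $F$, and every component has an end;*
3. *$\theta'=0$ near $K$, and $f'$ is as close to $f$ in $C^\infty(K)$ as we wish;*
4. *if $\sup|\theta|\le\delta$, then $f'$ is special and unobstructed.*

*Proof.* There are two small parameters. The number $\varepsilon$ will depend only on $m$ and $\theta_*$, and we then let $d\to0$. Constants $C,c$ depend only on $m$ and $\theta_*$. Constants $C'$ may also depend on $L$, $K$ and $\varepsilon$, but not on $d$.

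**Step 1: the grafts.** Form $G_\varepsilon$ from $\varepsilon G$ by cutting off the potential of $E_0$ between $r=\frac18$ and $r=\frac16$, and discarding the part $r>\frac14$ of that end. It coincides with $\mathbb R^m$ near its boundary. Its phase is supported in the cutoff annulus, and is $O(\varepsilon^k)$ there with all derivatives.

We need a version of $G_\varepsilon$ with phase $\vartheta$ near its boundary and phase $0$ at infinity. Fix a smooth nonincreasing function $\kappa$ on $[0,\infty)$ with compact support, such that $\kappa=1$ on $[0,1]$ and
$$|r\kappa'|+|r^2\kappa''|\le c_1/(1+\theta_*).$$
Here $c_1$ is a small dimensional constant. For $|\vartheta|\le\theta_*$ put
$$T_\vartheta(z)=e^{i\vartheta\kappa(|z|)/m}z .$$
This is the flow of a radial Hamiltonian. It preserves $|z|$, and it changes the metric by $O(c_1)$ in the scale-invariant $C^1$ norm.

Consider a Lagrangian plane at a point $z$, and write $z=x+iy$ in an orthonormal basis of that plane. The determinant formula for a rank-one perturbation of the identity shows that $T_\vartheta$ changes the phase of the plane by
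$$\vartheta\kappa+\arg\big(1-\lambda\,x\cdot y+i\lambda|x|^2\big),\qquad \lambda=\frac{\vartheta\kappa'(|z|)}{m|z|}. \tag{5.1}$$
The two terms have opposite signs, and each has absolute value at most $|\vartheta|$. So (5.1) has absolute value at most $|\vartheta|$.

**Step 2: the approximate solution.** No component of $L$ lies in $K$, since $\mathbb C^m$ contains no closed minimal submanifold. Choose a compact smooth domain $D\subset L\setminus K$ whose interior contains $\operatorname{supp}\theta$ and meets every component. Put $\sigma=\operatorname{dist}(\cdot,D)$. Choose $\sigma_0>0$ so small that:

* $\{\sigma\le\sigma_0\}$ is compact and misses $K$, and $L$ is $C^6$-close to flat at scale $\sigma_0$ near this set;
* $\sigma$ is smooth on $\{0<\sigma\le\sigma_0\}$, with $\sigma|\Delta\sigma|\le\frac12$ and $\sigma^{j-1}|\nabla^j\sigma|\le1$ for $j\le3$.

Let $\{x_j\}$ be a maximal $d$-separated subset of $D$, and put $\vartheta_j=\theta(x_j)$. For each $j$ use coordinates $z$ centred at $f(x_j)$, rescaled by $1/d$, and rotated by $SU(m)$ so that the oriented tangent plane is $e^{i\vartheta_j/m}\mathbb R^m$. On the intrinsic ball $B(x_j,10d)$, $L$ is a graph over this plane with potential $O(d)$. Let $r_j$ be the radius in that plane.

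Cut off the potential so that $L$ is flat for $r_j\le\frac14$ and unchanged for $r_j\ge\frac13$. Then replace the disc $r_j\le\frac14$ by the *graft* $T_{\vartheta_j}(G_\varepsilon)$. These modifications have disjoint supports in $L$. They produce a conifold $L_d$, with phase $\theta_d$.

Define a smooth function $\tilde\theta$ on $L_d$ as follows. On the $j$-th graft it is (5.1) with $\vartheta=\vartheta_j$, which equals $\vartheta_j$ for $|z|\le1$. On $\frac14\le r_j\le\frac13$ it is a convex interpolation between $\vartheta_j$ and $\theta$. Elsewhere it is $\theta$. Thus $\sup|\tilde\theta|\le\sup|\theta|$.

Let $\mathcal N\subset L_d$ consist of the grafts and of what remains of $\{\sigma\le\sigma_0\}$. Define a function $\ell$, the scale $\rho$ (up to a bounded factor), and two weights $a,b$ by the following table.

| region | $\ell$ | $\rho$ | $a$ | $b$ |
|---|---|---|---|---|
| grafts | $1+\lvert z\rvert$ | $d(\varepsilon+\lvert z\rvert)$ | $\ell^{-5/2}$ | $\ell^{-5/2}$ |
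| rest of $\mathcal N$ | $1+\sigma/d$ | $d\,\ell$ | $\ell^{-3/2}$ | $\ell^{-5/2}$ |
| outside $\mathcal N$ | | $\rho_L$ | $d^{3/2}w_L$ | $d^{5/2}w_L$ |

We measure 1-forms by $\|\cdot\|_a$ and functions by $\|\cdot\|_b$. For fixed $d$, both weights are equivalent to the standard weight of $L_d$.

On $\mathcal N$ the rescaled geometry is bounded independently of $L$, $\varepsilon$ and $d$, and we have $a\le1$ and $a^2\le b$. Outside $\mathcal N$ we have $a\le C'd^{3/2}$ and $a^2\le C'd^{1/2}b$. So for small $d$, (2.2) gives
$$\|DQ(\xi)\eta\|_b\le C\|\xi\|_a\|\eta\|_a\quad\text{for }\|\xi\|_a\le c. \tag{5.2}$$
The functions $\theta_d$ and $\tilde\theta$ are supported where $\ell\le C$. By construction,
$$\|\theta_d-\tilde\theta\|_b\le C\varepsilon^k+C'd,\qquad\|\tilde\theta\|_b\le C\sup|\theta|+C'd. \tag{5.3}$$

**Step 3: a barrier.** We construct a continuous function $\mathcal B>0$ on $\mathcal N$ with
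$$\Delta\mathcal B\le-b,\qquad \mathcal B\le C\varepsilon^{-q}d^2,\qquad \mathcal B\le C\varepsilon^{-q}d^2\ell^{-1/2}\ \text{ on the grafts}. \tag{5.4}$$
The first inequality means that at each point some smooth function touching $\mathcal B$ from above satisfies it. This suffices for the maximum principle.

Identify each graft with a subset of $G$, and put $\mathcal B_1=\varepsilon^{-q}\beta$ on it. Near the boundary of the $j$-th graft this equals $\varepsilon^{-q}\beta_\infty-r_j^{-q}$. Extend it to the rest of $\mathcal N$ by
$$\mathcal B_1=\varepsilon^{-q}\beta_\infty-\big(\min(5,\min_jr_j)\big)^{-q}.$$

On the grafts, Lemma 4.2 and scaling give $d^2\Delta\mathcal B_1\le-c\,\ell^{-5/2}$. Indeed, the cutoff and the twist change the metric only slightly, and only where $\mathcal B_1$ is one of the explicit strictly superharmonic radial functions.

Off the grafts, $\mathcal B_1$ is the minimum of a constant and of the functions $\varepsilon^{-q}\beta_\infty-r_j^{-q}$, and the rescaled metric is Euclidean up to $C'd$. Hence $\Delta\mathcal B_1\le0$ there. Where $\sigma\le3d$, maximality of the net gives $\min_j r_j<5$, so $d^2\Delta\mathcal B_1\le-c$.

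Next let $\mathcal B_2=H(\sigma/d)$, extended by zero over the grafts. Here $H$ is smooth with $0\le H\le1$, $H(s)=0$ for $s\le1$, and $H(s)=1-s^{-1/2}$ for $s\ge2$. Since $\sigma|\Delta\sigma|\le\frac12$,
$$d^2\Delta\mathcal B_2\le C\ \text{ for }\sigma\le2d,\qquad d^2\Delta\mathcal B_2\le-\tfrac12(\sigma/d)^{-5/2}\ \text{ for }\sigma\ge2d.$$
So $\mathcal B=d^2(C\mathcal B_1+2\mathcal B_2)$ satisfies (5.4) for $C$ large.

**Step 4: the right inverse.** Let $\|h\|_b\le1$. Solve $\Delta u_1=h$ with zero boundary values on an exhaustion of $\mathcal N$. The barrier gives a limit $u_1$ with $|u_1|\le\mathcal B$. It is the unique solution vanishing on $\partial\mathcal N$ and at infinity, so it is linear in $h$.

Let $\chi$ be a cutoff equal to $1$ on the grafts and for $\sigma\le\sigma_0/4$, and equal to $0$ for $\sigma\ge\sigma_0/2$. Schauder estimates give $|d(\chi u_1)|_x\le C(\rho^{-2}\sup_{B(x,2\rho)}\mathcal B+b)$. Since $\rho\ge c\,\varepsilon d\,\ell$ on $\mathcal N$, (5.4) yields
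$$\|d(\chi u_1)\|_a\le C\varepsilon^{-q-2}\le C\varepsilon^{-m-1}.$$

The remainder $h'=h-\Delta(\chi u_1)$ is supported in $\{\sigma\ge\sigma_0/4\}$. Regard it as a function on the *fixed* conifold $L$, where $\|h'\|_{w_L}\le C'd^2$. Let $u_2=Sh'$, with $S$ given by Lemma 2.2 for $U=\operatorname{int}D$. Then $\|u_2\|_{\mathcal U}\le C'd^2$, and $\Delta u_2=h'$ outside $D$.

Transfer $u_2$ to a function $\tilde u_2$ on $L_d$. To do so, interpolate to the constant $u_2(x_j)$ on $\frac14\le r_j\le\frac13$, and extend by this constant over the $j$-th graft.

The oscillation of $u_2$ on the $j$-th disc is at most $C'd^3$. So $|d\tilde u_2|_x\le C'd/\ell$ on $\mathcal N$, and $d\tilde u_2=0$ on the grafts. Off the grafts we have $\ell\le C'/d$ in $\mathcal N$. Outside $\mathcal N$ we have $|d\tilde u_2|_x\le C'd^2w_L$. Finally, $\Delta\tilde u_2-h'$ is supported off the grafts and in $\{\sigma\le d\}$, where $b\ge c$. Therefore
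$$\|d\tilde u_2\|_a\le C'd^{1/2},\qquad\|\Delta\tilde u_2-h'\|_b\le C'd .$$

So $h\mapsto d(\chi u_1+\tilde u_2)$ inverts $\operatorname{div}$ up to an error of norm $C'd$. For small $d$ we obtain a right inverse $P$ with
$$\|P\|\le C\varepsilon^{-m-1}. \tag{5.5}$$
Every constant depending on $L$ has been absorbed by a positive power of $d$.

**Step 5: the nonlinear equation.** Put $\delta=\varepsilon^k$. Let $s=1$ if $\sup|\theta|\le\delta$, and $s=\delta/\sup|\theta|$ otherwise. We solve
$$\Theta(\xi)=(1-s)\tilde\theta\quad\text{on }L_d .$$
By (5.3), the error at $\xi=0$ has norm at most $C\varepsilon^{2m+3}+C'd$. By (5.2) and (5.5), Lemma 2.1 applies once this is at most $c\,\varepsilon^{2m+2}$. That holds if we first fix $\varepsilon=\varepsilon(m,\theta_*)$ small, and then take $d$ small.

Let $f'$ be the resulting deformation of $L_d$. Its phase is $(1-s)\tilde\theta$, which gives 1 and 2. Near $K$ both phases vanish and $|\xi|_x\le C'd^{3/2}$, so 3 follows from elliptic regularity. If $s=1$, then $D\Theta(\xi)$ is the divergence of $f'$ and is onto, which gives 4. ∎

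## 6. Self-intersections

Let $M\to\mathbb C^m$ be a connected unobstructed special conifold with at least one end. By the implicit function theorem, its small special deformations $f_\xi$ form a manifold $\mathcal M$, whose tangent space at $M$ is the finite-dimensional space $\mathcal H=\ker\operatorname{div}$. By elliptic regularity, $(\xi,y)\mapsto f_\xi(y)$ is smooth on $\mathcal M\times M$.

Say that $M$ is *ample* at a tuple $(y_1,\dots,y_l)$ of distinct points if the evaluation $\mathcal H\to\bigoplus T^*_{y_i}M$ is onto.

**Lemma 6.1.** *Let $\mathcal T$ be a compact set of $l$-tuples of distinct points. Let $U\subset M$ be an open ball whose closure contains none of these points. Then there are $x_1,\dots,x_n\in U$ with the following property. Attach to $M$ at each $x_e$, by Proposition 3.1, any plane forming a Lawlor pair with $T_{x_e}M$. For small $t$, the result $M_t$ is ample at every tuple in $\mathcal T$.*

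*Proof.* Consider the functionals $\Lambda(\eta)=\sum\eta_{y_i}(v_i)$, where $(y_i)\in\mathcal T$ and $\sum|v_i|^2=1$. Those that vanish on $\mathcal H$ form a compact set $\mathcal Z$. For $\Lambda\in\mathcal Z$, define a distribution $v_\Lambda$ by
$$v_\Lambda(\operatorname{div}\eta)=\Lambda(\eta),\qquad\eta\in\mathcal X. \tag{6.1}$$
This is well defined because $\operatorname{div}$ is onto.

The distribution $\Delta v_\Lambda$ is nonzero, of order one, and supported at the $y_i$. So $v_\Lambda$ is harmonic away from the $y_i$. It does not vanish identically there, since the Laplacian of a nonzero distribution supported at finitely many points has order at least two. By unique continuation, $v_\Lambda\not\equiv0$ on $U$. By compactness of $\mathcal Z$, we can choose $x_1,\dots,x_n\in U$ such that no $v_\Lambda$ vanishes at all of them.

Suppose the conclusion fails along a sequence $t\to0$. Then there are functionals $\Lambda_t$ of the above form that vanish on $\mathcal H(M_t)$, and we may assume $\Lambda_t\to\Lambda$. Define $v_t$ on $M_t$ by (6.1).

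Proposition 3.1(b) with $h=0$ shows that $\Lambda\in\mathcal Z$. With general $h$, it shows that $v_t\to v_\Lambda$ as distributions on $U\setminus\{x_e\}$. The $v_t$ are harmonic there for smoothly convergent metrics, so the convergence is locally uniform.

After a change of sign, $v_\Lambda(x_e)>0$ for some $e$. So for small $t$ we have $v_t>0$ near a fixed small sphere $S$ about $x_e$. Let $W_t$ be the part of $M_t$ cut off by $S$ that contains the $e$-th new end. Let $H$ be the harmonic function on $W_t$ that vanishes on $S$ and tends to $1$ at infinity.

Choose a smooth convex function $\phi\not\equiv0$ that vanishes near $0$ and is affine on $[\epsilon,\infty)$. Extend $\eta=d(\phi(H))$ by zero to an element of $\mathcal X(M_t)$. Then $\Lambda_t(\eta)=0$. On the other hand, $\operatorname{div}\eta=\phi''(H)|dH|^2$ is nonnegative and not identically zero. For small $\epsilon$ it is supported where $v_t>0$. This contradicts (6.1). ∎

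**Theorem 6.2.** *Let $f:L\to\mathbb C^m$ be any conifold, and let $K\subset L\setminus\operatorname{supp}\theta$ be compact. Then there is a connected, generic, unobstructed special conifold $M$ that has the same vertices and cones, and contains an arbitrarily $C^\infty$-small perturbation of $f|_K$.*

*The asymptotic cones of $M$ are small rigid motions of those of $L$, together with finitely many planes. If $L$ is connected, $M$ is diffeomorphic to $L$ minus a finite set.*

*Proof.* Apply Proposition 5.1 finitely many times, with the same $\theta_*$. This gives an unobstructed special conifold in which every component has an end.

To join two components, choose a point outside $K$ on each. Join their tangent planes by a chain of Lawlor pairs with at least three intermediate planes. Translate the first and last intermediate planes to pass through the two chosen points, and translate the others generically. Then insert Lawlor necks between consecutive members of the chain, by Proposition 3.1. In this way we make $M$ connected.

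Links have dimension $m-1$ in $S^{2m-1}$, on which $SU(m)$ acts transitively. So by Lemma 2.3 and Sard's theorem we can make the links of the ends disjoint. The ends are then embedded and disjoint far out.

We now apply Lemma 6.1 three times, each time with $U$ far out on an end. Choose the new planes generically among the allowed planes through the points $f(x_e)$. Then they are transverse to $M$ and to each other, and all links remain disjoint. Each plane also misses the vertices, the other attaching points, and any other given finite set. By Proposition 3.1(a), $M_t$ is embedded near the necks.

1. Take $l=1$, and let $\mathcal T$ be a compact neighbourhood of the preimage of the vertices. Ampleness makes $(\xi,y)\mapsto f_\xi(y)$ a submersion for $y\in\mathcal T$ and small $\xi\in\mathcal M(M_t)$. By Sard's theorem, for almost every such $\xi$ no point maps to a vertex.

2. The set of pairs of distinct points with the same image is now compact. Take $l=2$, and let $\mathcal T$ be a compact neighbourhood of it. Each such pair for $M_t$ either lies in the interior of $\mathcal T$, or comes from a new plane and is transverse. On $\mathcal T$, the map $(\xi,y_1,y_2)\mapsto f_\xi(y_1)-f_\xi(y_2)$ is a submersion. So for almost every small $\xi$, any two sheets meet transversely. There are then finitely many multiple points.

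3. Take $l=3$, let $\mathcal T$ be a compact neighbourhood of the triples with a common image, and choose the new planes to miss the multiple points. The map $(f_\xi(y_1)-f_\xi(y_3),\,f_\xi(y_2)-f_\xi(y_3))$ is a submersion to $\mathbb R^{4m}$. Since $3m<4m$, almost every small $\xi$ gives no triple points.

Each round preserves the open conditions obtained before it. Attaching a plane by one neck only punctures $M$. ∎

## 7. Closing up the ends

**Proposition 7.1.** *Let $M\to\mathbb C^m$ be a connected, generic, unobstructed special conifold that has ends, all of them planar. After an arbitrarily small deformation of $M$, there is for every small $t$ a connected, generic, unobstructed special conifold $M_t\to\mathbb T^{2m}$ with the same cones, such that part of $t^{-1}M_t$ converges smoothly to $M$ on compact sets. It is obtained from $M$ by filling in the ends and taking connected sums with copies of $T^m$ and $S^1\times S^{m-1}$.*

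*Proof.* Call an SL plane *rational* if it is parallel to a subtorus. Rational planes are dense. To see this, let $\mathbb F$ be $\mathbb Q(i)$ or $\mathbb Q(\zeta)$, according to $\Gamma$. Matrices with entries in $\mathbb F$ are dense in $SU(2)$, which is a quadric over $\mathbb Q$ with a rational point. The coordinate copies of $SU(2)$ generate $SU(m)$, so such matrices are dense in $SU(m)$. They carry $\mathbb R^m$ to rational planes.

By Lemma 2.3 we may assume that the affine asymptotic planes $\Pi_1,\dots,\Pi_n$ of $M$ are rational and pairwise transverse, and that no three of them meet. Let $T_j$ be the subtorus through $0$ parallel to $\Pi_j$, and let $a_j$ be the charge of the $j$-th end.

Using chains, openness and density, insert auxiliary rational planes to form a cyclic sequence passing through $T_1,\dots,T_n$. We arrange that consecutive members form Lawlor pairs, that at least one auxiliary member separates any two $T_j$, and that all members are pairwise transverse. Realize the auxiliary planes by generically translated subtori. These miss $0$ and lie on no triple intersection.

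Let $A$ be the disjoint union of all these tori. Choose one intersection point of each consecutive pair, and assign to it a Lawlor neck whose charges have size $\kappa_e>0$. The balancing condition in (C) prescribes $\kappa_{\rm out}-\kappa_{\rm in}$ at each torus. The required value is $\pm a_j$ at $T_j$, with one common sign, and $0$ at the auxiliary tori. Since $\sum a_j=0$, these equations can be solved around the cycle. Adding a large constant makes all $\kappa_e$ positive.

Translate $T_j$ to the image of $t\Pi_j$. Apply Proposition 3.1 in case (C), with $M$ at the point $0$ and the Lawlor necks at the chosen intersections.

It remains to check genericity. Near the gluing points it follows from Proposition 3.1(a). Transverse double points of $A$ persist. Near any other point $p$ where several $T_j$ meet, the sheets are $o(t)$-close in $C^1$ to the corresponding planes $p+t\Pi_j$. These planes are pairwise transverse and no three of them meet, so only transverse double points occur. ∎

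## 8. Proofs of the main theorems

### Theorem B

Apply Theorem 6.2 to the disjoint union of the punctured cones $p_i+(\mathcal C_i\setminus\{0\})$. If $m=3$, the tangent planes at every double point form a Lawlor pair. Inserting Lawlor necks at all of them, by Proposition 3.1 in case (O), gives an embedded conifold. ∎

### Theorem C

We extend $f|_K$ to a closed graded Lagrangian. Choose $h:L'\to\mathbb R$ equal to $1$ near $K$ and to $-1$ outside a compact set, with $0$ as a regular value. Let
$$L=\{(x,s)\in L'\times\mathbb R:\ s^2=h(x)\}.$$
Map this closed manifold to $\mathbb C^m$ by $(x,s)\mapsto f(x)+JV$, where $V$ is given by (2.1) for the covector $\epsilon s\,dh_x$ and $\epsilon>0$ is small.

On the sheets $\pm s>0$ this map is $f_\xi$ with $\xi=\pm\frac23\epsilon\,d(h^{3/2})$. Along $s=0$ its differential has image $\ker dh\oplus\mathbb R J\nabla h$. So it is a Lagrangian immersion, and it agrees with $f$ near $K\times\{1\}$.

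On each sheet the tangent plane is the graph of a symmetric endomorphism of $T_xL'$. Let $\theta_\pm$ be the sum of the arctangents of its eigenvalues. As $s\to0^\pm$, one eigenvalue tends to $\pm\infty$ and the others tend to $0$. Hence $\theta_+$ and $\theta_-+\pi$ fit together to give an orientation and a grading, with phase $0$ near $K\times\{1\}$.

Theorem 6.2 now gives the first assertion. Proposition 7.1, rescaled by $R=1/t$, gives the second. ∎

### Theorem D

For necessity, remove small neighbourhoods of the singular points and use the differential of the immersion.

For sufficiency we use Gromov's relative h-principle for Legendrian immersions [EM, Chapter 16]; compare [HP]. It states the following. Let a bundle monomorphism from $TL$ to the contact distribution have Lagrangian images, and suppose it is the differential of a Legendrian immersion near a closed subpolyhedron. Then it is homotopic through such monomorphisms, relative to that subpolyhedron, to the differential of a Legendrian immersion.

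Place the truncated cones at distinct points. They are exact, so they lift to Legendrians in $\mathbb C^m\times\mathbb R$. By polar decomposition, the trivialization in the definition of formally bounding may be taken special unitary. It then defines a monomorphism as above, with phase $0$.

Apply the h-principle and project to $\mathbb C^m$. This gives a Lagrangian immersion of $L$ that agrees with the cones near the vertices. Lifting the phase along the homotopy gives a grading that vanishes there. So $L$ is a conifold without ends. Apply Theorem 6.2 and Proposition 7.1.

For the last assertion, let $\Sigma$ be the link of $\mathcal C$. Choose an immersed curve $\gamma:(0,1)\to\mathbb C\setminus\{0\}$ with $\gamma(u)=u$ near $0$ and $\gamma(u)=(1-u)e^{i\pi/m}$ near $1$. The map $(y,u)\mapsto\gamma(u)y$ on $\Sigma\times(0,1)$ is Lagrangian, with phase $\theta=\arg(\gamma^{m-1}\gamma')$. This phase is $0$ near $u=0$ and lies in $2\pi\mathbb Z$ near $u=1$. Adding small loops to $\gamma$ makes it $0$ there too. The differential of the map, multiplied by $e^{-i\theta/m}$, is the required trivialization. ∎

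### Theorem A

**The torus.** When $m=3$, every list is formally bounding. Indeed, take any connected oriented $W$ bounding the links, and take $W=Y$ if $N=0$. The 3-manifold $L$ is parallelizable, so the problem is to extend a map $\partial W\to SU(3)$ over $W$. This is possible because $SU(3)$ is 2-connected.

The proof of Theorem D gives a connected, generic, unobstructed special conifold in $\mathbb T^6$. Insert Lawlor necks at all its double points, by Proposition 3.1 in case (C) with $n=0$. We obtain a connected, embedded, unobstructed special conifold $M\subset\mathbb T^6$. Each such neck adds a summand $S^1\times S^2$, so the topology is as stated.

**The quotient.** Take $\Gamma=\mathbb Z[\zeta]^3$, and let $X$ be the smooth part of $\mathbb T^6/\langle\zeta\rangle$. We claim that for almost every $v\in\mathbb T^6$, the translate $M+v$ projects to a generic conifold in $X$.

For almost every $v$, the closure of $M+v$ misses the fixed points. A multiple point in the quotient gives a solution of
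$$x-\zeta y=(\zeta-1)v,\qquad x,y\in\overline M.$$
Multiplication by $\zeta-1$ is a covering of $\mathbb T^6$. So by Sard's theorem, for almost every $v$ no solution involves a vertex and all solutions are transverse.

A triple point requires in addition that $\zeta(x+v)-v=-\zeta^2x-\zeta y$ lies in $M$. The map $(x,y)\mapsto-\zeta^2x-\zeta y$ has rank at least $4$ unless $T_yM=\zeta T_xM$. This last condition is real analytic on the connected real-analytic manifold $M\times M$, and it fails on the diagonal. So it holds only on a null set.

The pairs $(x,y)$ that can give triple points therefore form a null set in the 6-manifold $M\times M$. Their images under $x-\zeta y$ form a null set in $\mathbb T^6$. This proves the claim.

Resolve the double points by Proposition 3.1 again. We obtain a connected, embedded, unobstructed special conifold $f:M'\to X$ with compact closure.

**The resolution.** As $s\to0$, $\omega_s\to\omega$ smoothly on compact subsets of $X\subset Z$ [To, RZ]. Also $\Omega_s=c_s\Omega$ on $X$, with $c_s\to1$. The form $\omega_s-\omega$ is exact on $X$. So Moser's method gives embeddings $\Psi_s$ of a fixed neighbourhood of $\overline{M'}$, tending smoothly to the identity, with $\Psi_s^*\omega_s=\omega$.

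At each vertex, $(\omega,\Psi_s^*\Omega_s)$ is an $SU(3)$-structure close to the standard one, so the two differ by a linear symplectic map close to the identity. Compose $\Psi_s$ with the flows of small cut-off quadratic Hamiltonians to arrange that $\Psi_s^*\Omega_s=\Omega$ at every vertex. Put
$$F_s(\xi)=\frac{f_\xi^*\Psi_s^*\operatorname{Im}\Omega_s}{\mathrm{vol}_{M'}},\qquad\xi\in\mathcal X(M').$$

The form $\Psi_s^*\Omega_s-\Omega$ tends to zero smoothly and vanishes at the vertices, and $\mu<3$. Hence $F_s$ maps a fixed ball of $\mathcal X$ to $\mathcal Y$, and $F_s\to F_0$ in $C^1$. By Stokes' theorem,
$$\int_{M'}F_s(\xi)\,\mathrm{vol}=c_s\int_{M'}\operatorname{Im}\Omega=0.$$

Now $F_0(0)=0$, and $DF_0(0)=\operatorname{div}$ maps onto the functions of integral zero. So the implicit function theorem gives $\xi_s\to0$ with $F_s(\xi_s)=0$.

The map $\Psi_s\circ f_{\xi_s}$ is an SL embedding into $(Z,\omega_s,\Omega_s)$, and it is smooth by elliptic regularity. In the Darboux charts given by $\Psi_s$, it differs from the prescribed cones by $O(r^{\mu-1})$, and its derivative differs by $O(r^{\mu-2})$. So its closure is a compact SL with the prescribed conical singularities. ∎
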